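\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\adj}{\operatorname{adj}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Small gaps of non-Hermitian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the smallest gaps between bulk eigenvalues of an $n\times n$ matrix with i.i.d.\ subgaussian entries are universal. After multiplication by $n^{3/4}$, the gaps and their locations converge to the same Poisson point process as for the complex Ginibre ensemble. No density and no matching of higher moments is assumed. For real entries the result holds away from the real axis, and it applies in particular to random $\pm1$ matrices.
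\end{abstract}
\maketitle

\section{Introduction}

A guiding principle of random matrix theory, going back to Wigner, is that the spacings between eigenvalues forget the law of the entries. For spacings of typical size this is now a theorem in great generality. The smallest spacing is a more severe test, because it lives on a scale polynomially finer than the typical one, where the arithmetic of discrete entries might be felt. For non-Hermitian matrices it is also one of the quantities that govern the cost of numerical diagonalization \cite{BGKS}.

We begin with the model. Let $\xi$ be a subgaussian random variable with $\E\xi=0$ and $\E|\xi|^2=1$. We assume either that $\xi$ is real (the \emph{real case}), or that its real and imaginary parts are i.i.d.\ (the \emph{complex case}). Let $X$ be an $n\times n$ matrix of independent copies of $\xi$, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $X/\sqrt n$, counted with multiplicity. By the circular law they fill the unit disc uniformly, so their typical spacing is $n^{-1/2}$. For Gaussian $\xi$ one obtains the Ginibre ensembles, which are determinantal in the complex case and Pfaffian in the real case.

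Most limit laws for the smallest gaps rest on exact formulas. The determinantal ensembles on the line and the circle were treated by Vinson \cite{V}, Soshnikov \cite{So} and Ben Arous--Bourgade \cite{BB}. Feng--Wei \cite{FW} treated C$\beta$E for integer $\beta$, and Feng--Tian--Wei \cite{FTW} treated GOE. Feng, Li and Yao \cite{FLY} settled GSE, the last of the classical Gaussian and circular ensembles. In the plane, Poisson limits at the scale $n^{-3/4}$ were obtained by Shi--Jiang \cite{SJ} for the complex Ginibre ensemble, by Lopatto--Meeker \cite{LM} for the non-real eigenvalues of the real Ginibre ensemble, and by Charlier \cite{Ch} for random normal matrices. See also \cite{Th} for the order of the smallest gap of Coulomb gases, and \cite{FY,MY} for zeros of random analytic functions.

For Wigner matrices, universality of the extreme gaps was proved by Bourgade \cite{B} and Landon--Lopatto--Marcinek \cite{LLM} under additional assumptions on the entries. For non-Hermitian matrices, universality at the scale of the typical spacing was established only recently, by Maltsev--Osman \cite{MO}, Dubova--Yang \cite{DY} and Osman \cite{O}. For the smallest gap of a non-Gaussian i.i.d.\ matrix, the results we know of are polynomial lower bounds with non-sharp exponents, such as those of Ge \cite{Ge} and Luh--O'Rourke \cite{LO}.

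There are two obstacles to following the Hermitian route. Under the Brownian dynamics, non-Hermitian eigenvalues do not solve a closed equation. Moreover, changing a single entry typically changes the square of the smallest gap by an amount comparable to itself, so there is no small parameter for an entry-by-entry comparison. In this paper we take a different route and determine the limit law.

\subsection{Main results}
Let $\mathbb D=\{|z|<1\}$ in the complex case and $\mathbb D=\{|z|<1,\ \operatorname{Im}z>0\}$ in the real case. Consider the point process
$$
\Upsilon_n=\sum_{i<j}\delta_{\left(n^{3/4}|\lambda_i-\lambda_j|,\ (\lambda_i+\lambda_j)/2\right)}
$$
restricted to $[0,\infty)\times\mathbb D$.

\begin{thm}\label{main}
$\Upsilon_n$ converges in distribution, in the vague topology, to the Poisson point process $\Upsilon$ on $[0,\infty)\times\mathbb D$ with intensity
$$
\E\Upsilon(A\times O)=\frac{|O|}{\pi}\int_Au^3\dd u,
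$$
where $|O|$ is the area of $O$.
\end{thm}

The theorem concerns compact subsets of $\mathbb D$. We make no claim at the unit circle or, in the real case, at the real axis. The law of each of the smallest gaps follows at once.

\begin{cor}
Let $O\subset\mathbb D$ be compact, with $|O|>0$ and $|\partial O|=0$. Let $t_k$ be the $k$-th smallest of the distances $|\lambda_i-\lambda_j|$, $i<j$, with midpoint in $O$. Then for every $x>0$,
$$
\lim_{n\to\infty}\P\left(\Big(\frac{|O|}{4\pi}\Big)^{1/4}n^{3/4}t_k\le x\right)=\int_0^x\frac{4}{(k-1)!}\,y^{4k-1}e^{-y^4}\dd y .
$$
\end{cor}

We now outline the proof. Let $A\subset[0,\infty)$ be a finite union of bounded intervals and let $O\subset\mathbb D$ be a closed rectangle. For each integer $k_0$ we construct in Section \ref{sec4} an auxiliary count $\widetilde N$, which retains only the suitably nondegenerate small gaps. It has the following two properties.

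\begin{lem}\label{equiv}
$\P\big(\widetilde N\ne\Upsilon_n(A\times O)\big)\to0$ as $n\to\infty$.
\end{lem}

\begin{lem}\label{fact}
For $k\le k_0$, the $k$-th factorial moment of $\widetilde N$ converges to $(\E\Upsilon(A\times O))^k$.
\end{lem}

Since $k_0$ is arbitrary, the Bonferroni inequalities show that $\Upsilon_n(A\times O)$ converges in law to $\Upsilon(A\times O)$. The proofs apply verbatim when $O$ is a finite union of rectangles and $A$ varies from one rectangle to another. Theorem \ref{main} then follows from Kallenberg's criterion.

The idea is to condition on all but $m$ rows of $X$, with $m$ large and fixed. Locally the eigenvalues are then the zeros of the determinant of a random holomorphic $m\times m$ matrix function, built from the kernel of the other rows. Measure distances in units of the typical spacing. We show that the conditional intensity of gaps of size $\delta$, divided by $\delta^4$, is almost the same for $\delta=n^{-1/4}$ as for small fixed $\delta$. At fixed $\delta$ it can be read off from \cite{MO,DY,O}.

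Two points require new arguments. First, we use no rate in bulk universality, so we cannot afford the usual factors $n^{o(1)}$ in estimates of how the kernel moves with the spectral parameter. In Section \ref{sec3} we obtain estimates without such factors, from loop equations whose test matrices are the projections onto the kernels. Second, we need a local limit theorem at exactly the scale where a sum of $n$ discrete entries shows its lattice structure. We avoid all arithmetic by observing that the events in question are invariant under the unitary group $U(m)$, which forces their Fourier transforms to decay (Lemma \ref{compare}).

Several of our tools are borrowed. The moment method for a thinned process is as in \cite{So,BB,FLY}, and the use of Taylor coefficients on a fine grid is as in \cite{CN,MY}. The cumulant expansion and its use for high moments come from \cite{KKP,LS,HKR}. The distance arguments for singular values and the seminorm in Lemma \ref{compare} come from \cite{RV,TV}. Section \ref{sec3} is related to the bounds on overlaps of singular vectors in \cite{CEHS,CEX}, which hold up to factors $n^{o(1)}$ and are not used here.

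\bigskip
\emph{Notation.} We write $a\lesssim b$ if $|a|\le Cb$. Constants $C,c>0$ may depend on $\xi$ and on fixed parameters, but not on $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is $1-O(n^{-L})$ for every $L$. We write $a\prec b$ if $|a|\le n^\nu b$ w.o.p.\ for every $\nu>0$. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$, and $s_1\le s_2\le\cdots$ are the singular values in increasing order. Integrals over $\C$ are with respect to area.

\section{Preliminaries}\label{sec2}

From now on we work with the eigenvalues of $X$ itself, which have density $1/\pi$. We call $z$ a \emph{bulk point} if $z/\sqrt n$ or $\bar z/\sqrt n$ lies in a fixed compact subset of $\mathbb D$, which we enlarge slightly when needed. All estimates are uniform over bulk points. Two elementary computations that concern only real entries are postponed to Section \ref{sec7}.

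\subsection{Resolvents}
For $0\le\ell<n$ let $J=(I_{n-\ell}\ \,0)$ and $B=B(z)=J(X-z)$. Thus $B$ is $X-z$ without its last $\ell$ rows, and we call $\ell$ the \emph{level}. For $\eta\ge0$ put
$$
K=(BB^*+\eta^2)^{-1},\qquad R=B^*K,\qquad P=I-RB,\qquad u=\log\det(BB^*+\eta^2).
$$
If $\eta>0$, then $P=\eta^2(B^*B+\eta^2)^{-1}$. Unless stated otherwise $\eta=0$. Then $P$ is the orthogonal projection onto $\ker B$, and we take this as its definition when $BB^*$ is singular. This projection increases with $\ell$.

Let $\partial_{ab},\bar\partial_{ab}$ be the Wirtinger derivatives in $X_{ab}$, $a\le n-\ell$. For every $\eta$,
\begin{equation}\label{der}
\begin{gathered}
\partial_{ab}K=-Ke_ae_b^TR,\qquad \partial_{ab}P=-Re_ae_b^TP,\qquad\partial_{ab}u=R_{ba},\\
\partial_{ab}R=-Re_ae_b^TR,\qquad\bar\partial_{ab}R=Pe_be_a^TK,
\end{gathered}
\end{equation}
and the remaining derivatives are obtained by taking adjoints. Suppose that $\nu<1/4$ and that all entries satisfy
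\begin{equation}\label{sizes}
|K_{ab}|\le n^\nu,\qquad|R_{ab}|\le n^{-1/2+\nu},\qquad|P_{ab}|\le n^{-1+\nu}.
\end{equation}
By \eqref{der}, each differentiation improves these bounds by a factor $O(n^{-1/2+\nu})$. They therefore persist, up to a factor $2$, when one entry of $X$ changes by $O(\log n)$.

Taylor's formula gives the cumulant expansion
\begin{equation}\label{cum}
\E[X_{ab}h]=\E[\mathfrak d_{ab}h]+\E[\mathfrak d^{(2)}_{ab}h]+\text{remainder},\qquad\mathfrak d_{ab}=\bar\partial_{ab}+(\E\xi^2)\partial_{ab}.
\end{equation}
Here $\mathfrak d^{(2)}_{ab}$ is a fixed linear combination of the second derivatives in $X_{ab}$, and the remainder is controlled by the third derivatives. For an $n\times(n-\ell)$ matrix $\Psi=\Psi(X)$ we define
$$
\cL\Psi=\Tr(JX\Psi)-\sum_{a,b}\mathfrak d_{ab}\Psi_{ba},\qquad\nabla_\Psi=\sum_{a,b}\Psi_{ba}\mathfrak d_{ab}.
$$
Thus $\E[\Phi\,\cL\Psi]=\E[\nabla_\Psi\Phi]$, up to the last two terms of \eqref{cum}. The contributions of $(\E\xi^2)\partial_{ab}$ are called \emph{transposed terms}. They vanish in the complex case.

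We use the local law for the Hermitization of $X-z$, written in our normalization.

\begin{thm}[{\cite[Section 5]{AEK}}]\label{locallaw}
Let $X$ have independent centered entries with variance one and uniformly bounded moments of every order. Let $\ell=0$ and $\eta=\kappa/\sqrt n$, where $n^\nu\le\kappa\le n$ for some fixed $\nu>0$. There is a deterministic $v=(1-|z|^2/n)^{1/2}+O(\kappa/n)$ such that, for bulk $z$,
$$
|\kappa K_{ab}-v\delta_{ab}|+\Big|\frac n\kappa P_{ab}-v\delta_{ab}\Big|+\big(\sqrt n\,|R_{ab}|-C\delta_{ab}\big)_+\prec\kappa^{-1/2}.
$$
\end{thm}

By a net argument this holds simultaneously for all bulk $z$. By the usual monotonicity in $\eta$, it implies that \eqref{sizes} holds w.o.p.\ for $1\le\kappa\le n^{\nu/2}$.

\subsection{Bulk universality}
Let $\mathrm{Gin}$ be the law of the determinantal process on $\C$ with kernel $\pi^{-1}e^{z\bar w-|z|^2/2-|w|^2/2}$. It is stationary, ergodic, and determined by its correlation functions.

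\begin{thm}[\cite{MO} in the complex case; \cite{DY,O} in the real case]\label{univ}
For each fixed $z_0\in\mathbb D$, all correlation functions of the eigenvalues of $X-\sqrt nz_0$ converge to those of $\mathrm{Gin}$ when tested against smooth compactly supported functions.
\end{thm}

\begin{lem}\label{lln}
Let $\Pi_n$ be the law, given $X$, of the spectrum of $X-z$ with $z$ uniform in $\sqrt n\,O$. Then $\Pi_n\to\mathrm{Gin}$ weakly, in probability.
\end{lem}
\begin{proof}
By Theorem \ref{univ} and dominated convergence, $\E\Pi_n\to\mathrm{Gin}$. Hence $(\Pi_n)$ is tight, and every limit in distribution is a random stationary law with mean $\mathrm{Gin}$. Ergodic laws are extremal, so this limit equals $\mathrm{Gin}$ almost surely.
\end{proof}

\subsection{Gaussian coupling}
Zaitsev's theorem \cite{Z} states the following. A sum $S$ of independent centered vectors in $\mathbb R^d$ of length at most $\tau$ can be coupled with a Gaussian vector $S'$ of the same covariance so that $\P(|S-S'|>s)\le Cd^{5/2}\exp(-s/(Cd^{5/2}\tau))$. Truncating $\xi$ at $\log n$, we obtain the next lemma.

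\begin{lem}\label{couple}
Let $x$ be a row of $X$, and let $V$ be a deterministic $n\times d$ matrix, $d\le n$, whose rows have length at most $\tau$. Then $xV$ can be coupled with $gV$ so that $|xV-gV|\prec d^3\tau$. Here $g$ is a standard Gaussian row, real in the real case and complex in the complex case.
\end{lem}

\section{Kernel estimates}\label{sec3}

In this section we study how $\ker B(z)$ moves with $z$. The outcome is Lemma \ref{gamma}, which is all that is used later. Let $\nu_0>0$ be a sufficiently small absolute constant.

\subsection{A priori bounds}
\begin{lem}\label{apriori}
Let $1\le\ell\le2n^{\nu_0}$.
\begin{enumerate}
\item[(i)] $P_{bb}(z)\prec\ell^2/n$, simultaneously for all $b$ and all bulk $z$. The same holds if any other set of $\ell$ rows is deleted.
\item[(ii)] Given $L$, let $\ell_0(L)\le\ell\le n^{\nu_0}$. With probability $1-O(n^{-L})$, at every bulk $z$ the matrix $B(z)$ has full rank and \eqref{sizes} holds with $\nu=3\nu_0$.
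\item[(iii)] For $i>n-\ell$, bulk $z$ and every $p$, we have $\E(nP_{ii}(z))^p\lesssim\ell^p$.
\end{enumerate}
Parts (i) and (ii) remain true if the entries of $X$ are multiplied by deterministic signs.
\end{lem}
\begin{proof}
(i) Take $K,R,P$ at level $0$ with $\kappa=\ell^2n^\nu$, and let $S$ be the set of deleted rows. By Woodbury's identity, the projection onto the kernel of the other rows is at most $P+R_S(K_{SS})^{-1}R_S^*$, where $R_S$ consists of the columns of $R$ in $S$. By Theorem \ref{locallaw}, w.o.p.\ $\kappa K_{SS}\ge v/2$ and $n\sum_{i\in S}|R_{bi}|^2\lesssim1$. So the diagonal entries are $O(\kappa/n)$.

(ii) The distance from the $a$-th row of $B$ to the span of the other rows is $K_{aa}^{-1/2}$. Condition on the other rows, and let $V$ consist of $\ell_0$ orthonormal vectors of their kernel. The distance is at least $|(x-ze_a^T)V|$, where $x$ is the $a$-th row of $X$. As a real vector, $gV$ has at least $\ell_0$ covariance eigenvalues that are at least $1/2$. So (i) and Lemma \ref{couple} give $\P(K_{aa}>n^{2\nu_0})\lesssim n^{-\nu_0\ell_0}$. Take a union bound over $a$ and over an $n^{-10}$-net of bulk points. On the net $\|K\|\le n^2$, so the bound extends to all $z$ up to a factor $2$. Finally, $Re_a$ has length $K_{aa}^{1/2}$ and lies in the kernel of the other rows, so (i) bounds its entries.

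(iii) Return to level $0$ with $\eta=\kappa/\sqrt n$, and put $\alpha=\alpha_\kappa=\kappa^{-1}\eta^2\Tr K=\kappa^{-1}\Tr P$. Fix $c_*>0$ with $1-|z|^2/n\ge25c_*^2$. We claim that for every $j$,
\begin{equation}\label{alpha}
\P(\alpha_\kappa<c_*)\lesssim\kappa^{-j},\qquad1\le\kappa\le cn.
\end{equation}
Let $\nu>0$ be small in terms of $j$. For $\kappa\ge n^\nu$, Theorem \ref{locallaw} gives $\alpha\ge4c_*$ w.o.p. For $\kappa\le n^\nu$, \eqref{der} and $BP=\eta^2R^*$ give
\begin{align*}
\cL P&=\kappa\alpha(z+\Tr R^*)+\eta^2\Tr R^*+O(\alpha\sqrt n),\\
\cL R&=n(1-\alpha^2)+z\Tr R-\kappa\alpha+O(\alpha n/\kappa).
\end{align*}
The errors are the transposed terms, which are bounded by $\|R\|_F\|P\|_F$ and $\|R\|_F^2$. Hence, w.o.p., whenever $\alpha\le1$,
$$
\frac\alpha n\cL R-\frac z{\kappa n}\overline{\cL P}=\alpha\big(1-|z|^2/n-\alpha^2\big)+O(1/\kappa).
$$
Also $|\nabla_\Psi\alpha|\lesssim\alpha\|\Psi\|\|R\|$, with $\|P\|\le1$ and $\|R\|\le\sqrt n/\kappa$. Let $0\le\phi\le1$ be smooth, equal to $1$ on $[c_*,2c_*]$ and supported in $[c_*/2,3c_*]$. Multiply the last display by $\phi(\alpha)^j$ and apply \eqref{cum}. By \eqref{sizes}, the higher terms contribute $O(n^{-1/3})$. We obtain
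$$
\E\phi(\alpha)^j\lesssim\kappa^{-1}\E\phi(\alpha)^{j-1}+n^{-1/3},
$$
and by iteration $\P(\alpha_\kappa\in[c_*,2c_*])\lesssim\kappa^{-j}$. Doubling $\kappa$ changes $\alpha$ by a factor at most $2$. So if $\alpha_\kappa<c_*$, then outside a negligible event $\alpha_{2^i\kappa}\in[c_*,2c_*]$ for some $i$ with $2^i\kappa\le n^\nu$. Summing over $i$ proves \eqref{alpha}.

Now work at level $\ell$. The $i$-th column $y$ of $B$ does not involve $z$. Let $B'$ be $B$ without this column, and let $K'=(B'B'^*+\eta^2)^{-1}$. Schur's formula gives $P_{ii}\le(1+y^*K'y)^{-1}$, and interlacing gives $\eta^2\Tr K'\ge\kappa\alpha_\kappa-\ell$. Since $\eta^2\|K'\|\le1$, the Hanson--Wright inequality and \eqref{alpha} yield $\P(nP_{ii}>C\kappa)\lesssim\kappa^{-j}$ for $C\ell\le\kappa\le cn$. This proves (iii).
\end{proof}

\subsection{Loop equations}
Define
$$
D(z)=z-\partial_{\bar z}u=z+\overline{\Tr(RJ)},\qquad q=\partial_z\partial_{\bar z}u=1-\partial_zD,
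$$
and
$$
Y(z,w)=\ell-\Tr P(z)P(w)=\|(I-P(w))P(z)\|_F^2=\tfrac12\|P(z)-P(w)\|_F^2 .
$$
By the Cauchy--Binet formula $u$ is subharmonic, so $q\ge0$.

In this subsection $\ell_0(p)\le\ell\le n^{\nu_0}$, and expectations are restricted to the event of Lemma \ref{apriori}(ii). We write $\|\cdot\|_p$ for the largest $L^p$ norm over all deterministic sign changes of the entries of $X$.

\begin{lem}\label{stein}
Let $z,w$ be bulk points, and let $\Psi$ be $P(w)J^T$ or $(I-P(z))P(w)J^T$. Let $Z$ be $\int\omega(y)u(y)\dd y$ or $\int\omega(y)Y(z,y)\dd y$, minus a constant of polynomial size, where $\omega$ is real, supported on bulk points, and $\int|\omega|\lesssim1$. Then for $p\ge3$ and every choice of signs,
$$
\E[Z^{2p-1}\cL\Psi]=(2p-1)\E[Z^{2p-2}\nabla_\Psi Z]+O\Big(n^{-1/13}\big(\|Z\|_{2p}+n^{-1/13}\big)^{2p-1}\Big).
$$
\end{lem}
\begin{proof}
Replace $\eta=0$ by $\eta=n^{-100}$. On the event of Lemma \ref{apriori}(ii) the change is absorbed in the error term. Off that event, all functions below and their first five derivatives are at most $(n+\|X\|)^{Cp}$, so their contribution is negligible when $\ell_0(p)$ is large.

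Apply \eqref{cum} to $h_{ab}=\Psi_{ba}Z^{2p-1}$ and sum over $a,b$. By \eqref{der} and \eqref{sizes}, every derivative of $Z$ of order $r\ge1$ is $O(n^{-r/2+C\nu_0})$. Hence every derivative of $h_{ab}$ of order $r\le5$ is bounded by
\begin{equation}\label{hder}
n^{-1-r/2+C\nu_0+5/13}\big(|Z|+n^{-1/13}\big)^{2p-1}.
\end{equation}
This suffices for the $n^2$ remainders and for the $n$ terms $\E\mathfrak d^{(2)}_{aa}h_{aa}$.

For $a\ne b$, change the signs of the $b$-th row and the $b$-th column of $X$. This is a conjugation, so it preserves $Z$ and changes the sign of $\mathfrak d^{(2)}_{ab}h_{ab}$. It changes at most $2n$ entries and preserves their first two moments. Replacing these entries one at a time, we bound $2\E\mathfrak d^{(2)}_{ab}h_{ab}$ by $O(n)$ times the largest expectation of \eqref{hder} with $r=5$. The sum over $a,b$ is again within the stated error.
\end{proof}

\begin{lem}\label{moments}
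Fix $\chi,\phi\in C_c^\infty(\C)$ with $\phi\ge0$, and let $z,z_1$ be bulk points. Then
\begin{equation}\label{Dmom}
\Big\|\int\chi(w-z)D(w)\dd w\Big\|_p+\Big\|\int\chi(w-z)(q(w)-1)\dd w\Big\|_p\lesssim\ell^{-1/2}.
\end{equation}
Put $Y_*(\zeta)=\ell|\zeta|^2/(\ell+|\zeta|^2)$, $\rho=1+|z_1-z|$, $a=\ell\rho/(\ell+\rho^2)$ and
$$
Z=\int\phi(w-z_1)\big(Y(z,w)-Y_*(w-z)\big)\dd w.
$$
Then
\begin{equation}\label{Ymom}
\|Z\|_p\lesssim a+\sqrt a+n^{-1/13},\qquad\text{and}\qquad\|Z\|_p\lesssim\rho^2\ell^{-1/3}\quad\text{if }\rho\le2\ell^{1/4}.
\end{equation}
\end{lem}
\begin{proof}
\emph{Step 1: identities.} Since $B(y)P(w)=(w-y)JP(w)$, we have
\begin{equation}\label{res}
R(y)JP(w)=\frac{(I-P(y))P(w)}{w-y}.
\end{equation}
Let $\Psi_1=P(w)J^T$, $\Psi_2=(I-P(z))P(w)J^T$, $\zeta=w-z$ and $Y=Y(z,w)$. We claim that, apart from transposed terms,
\begin{align}
\cL\Psi_1&=\ell D(w)+O(n^{-1/3}),&\nabla_{\Psi_1}u(y)&=\frac{Y(y,w)}{\overline{w-y}},\label{loop1}\\
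\cL\Psi_2&=YD(w)-\frac{\ell+|\zeta|^2}{\bar\zeta}\big(Y-Y_*(\zeta)\big)+O(n^{-1/3}),&|\nabla_{\Psi_2}Y(z,y)|&\le\frac{Y(z,y)}{|w-y|}.\label{loop2}
\end{align}
Indeed, $JXP(y)=yJP(y)$. Hence, by \eqref{sizes} and up to $O(n^{-1/3})$,
$$
\Tr(JX\Psi_1)=w\ell,\qquad\Tr(JXP(z)\Psi_1)=z(\ell-Y).
$$
By \eqref{der} and \eqref{res},
$$
-\sum_{a,b}\bar\partial_{ab}(\Psi_1)_{ba}=\ell(D(w)-w),\qquad-\sum_{a,b}\bar\partial_{ab}(P(z)\Psi_1)_{ba}=\frac{\ell Y}{\bar\zeta}+(\ell-Y)(D(w)-w).
$$
These four formulas give $\cL\Psi_1$ and $\cL\Psi_2$. Next, $\nabla_\Psi u(y)=\Tr(\Psi R(y)^*)$ and $\nabla_\Psi P(y)=-P(y)\Psi R(y)^*$. With \eqref{res} this gives the second half of \eqref{loop1}. It also gives $\nabla_{\Psi_2}P(z)=0$ and
$$
\overline{(w-y)}\,\nabla_{\Psi_2}Y(z,y)=\Tr\big[P(y)(I-P(z))\,P(w)\,(I-P(y))P(z)\big].
$$
The Cauchy--Schwarz inequality completes \eqref{loop2}.

By Lemma \ref{transposed}, the transposed terms are $O(\ell n^{-1/2})$ when all points are on the same side of the real axis, and are then absorbed in the error of Lemma \ref{stein}. In general their integral over $w$ in a bounded set is $O(\ell)$.

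\emph{Step 2: Jensen's formula.} Let $\vartheta_j$ be the principal angles between $\ker B(y)$ and $\ker B(y+\zeta)$. Put $\Xi_y(\zeta)=-\sum_j\log\cos^2\vartheta_j\ge Y(y,y+\zeta)$. The row spaces have the same nonzero angles, so $\Xi_y(\zeta)=u(y+\zeta)+u(y)-\log|h(\zeta)|^2$ with the polynomial $h(\zeta)=\det(B(y+\zeta)B(y)^*)$. Let $\zeta_i$ be its zeros. Jensen's formula gives
\begin{equation}\label{jensen}
\frac1{2\pi}\int_0^{2\pi}\Xi_y(re^{it})\dd t+2\sum_{|\zeta_i|<r}\log\frac r{|\zeta_i|}=T_y(r):=\frac2\pi\int_{|\zeta|<r}q(y+\zeta)\log\frac r{|\zeta|}\dd\zeta.
\end{equation}

\emph{Step 3: proof of \eqref{Dmom}.} Let
$$
Z_0=\Re\int\chi(w-z)D(w)\dd w=\int\Re(\bar\partial\chi)(y-z)\,(u(y)-|y|^2)\dd y.
$$
Integrate Lemma \ref{stein} for $\Psi_1$ against $\chi(w-z)$. By \eqref{loop1} and H\"older's inequality,
$$
\|Z_0\|_{2p}^2\lesssim\frac1\ell+\frac1\ell\Big\|\iint_{|y-z|,|w-z|\le C}\frac{Y(y,w)}{|w-y|}\dd w\dd y\Big\|_p.
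$$
The trivial bound $Y\le\ell$ gives $\|Z_0\|_{2p}\lesssim1$. Taking for $\chi$ the $\partial$-derivative of a bump function, we see that the integral of $q$ over any disc of fixed radius has bounded moments. By \eqref{jensen} the double integral is at most a constant times such an integral. Hence $\|Z_0\|_{2p}\lesssim\ell^{-1/2}$, and \eqref{Dmom} follows.

We record a consequence. On a disc of fixed radius, $D$ is the convolution of $1/(\pi\bar\zeta)$ with the restriction of $1-q$, plus an antiholomorphic function. On a smaller disc the latter equals its convolution with a radial bump function, which is controlled by \eqref{Dmom}. So the $L^{3/2}$ norm of $D$ on any disc of fixed radius has bounded moments.

\emph{Step 4: proof of \eqref{Ymom}.} Integrate Lemma \ref{stein} for $\Psi_2$ against $\phi(w-z_1)\bar\zeta/(\ell+|\zeta|^2)$. By \eqref{loop2},
$$
\|Z\|_{2p}\lesssim\frac a\ell\Big\|\int\phi\,Y|D|\Big\|_{2p}+\Big(\frac a\ell\Big\|\int\phi\,Y\Big\|_p\Big)^{1/2}+n^{-1/13}.
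$$
In the real case we must add $a+\sqrt a$ if $z$ and $z_1$ are on opposite sides of the axis. The bound $Y\le\ell$ gives the first part of \eqref{Ymom}. If $\rho\le2\ell^{1/4}$, then the points are on the same side, $a\le\rho$, and the first part gives $\|\int\phi Y\|_p\lesssim\rho^2$. By H\"older's inequality, $\int\phi Y|D|\lesssim\ell^{2/3}(\int\phi Y)^{1/3}\|D\|_{L^{3/2}}$. Inserting these two bounds gives the second part.
\end{proof}

\subsection{The kernel at a high level}
Fix an orthonormal basis $U(0)$ of $\ker B(z)$, written as an $n\times\ell$ matrix. The \emph{frame at $z$} is the basis $U(\zeta)$ of $\ker B(z+\zeta)$ with $U(0)^*U(\zeta)=I$. It exists, and is holomorphic, wherever $B(z+\zeta)$ has full rank and no principal angle equals $\pi/2$.

\begin{lem}\label{high}
There is an absolute constant $r_0>0$ with the following properties. Let $\ell\le n^{\nu_0}$, fix $d$ and $p$, and let $z,w$ be bulk points.
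\begin{enumerate}
\item[(i)] With probability $1-O(\ell^{-p})$, the frame at $z$ exists for $|\zeta|\le r_0$, it satisfies $\|U(\zeta)-U(0)\|_F\le1/2$, its last $\ell$ rows form a matrix of norm at most $\ell^2/\sqrt n$, and $U'(0)$ has at least $d$ singular values that are at least $1/\ell$.
\item[(ii)] $\Tr P(z)P(w)\prec\ell^2|z-w|^{-1/7}$, simultaneously for all $z,w$.
\item[(iii)] Let $\ell\ge n^\nu$ for a fixed $\nu>0$, and let $|z-w|\le\ell^{1/4}$. Then w.o.p.\ $(I-P(w))P(z)$ has at least $d$ singular values that are at least $|z-w|/\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We may assume that $\ell$ is large. By Lemma \ref{moments}, with probability $1-O(\ell^{-p})$ any fixed finite family of the integrals in that lemma, with $z_1=z$, is smaller than any fixed tolerance.

Let $r$ be a small absolute constant. Then the integral of $q$ over $|y-z|\le2r$ is at most $Cr^2$. So some $y$ with $|y-z|\le r/8$ has $T_y(r)\le Cr^2$. By \eqref{jensen}, $h$ has no zero in $|\zeta|\le r/2$. There $\Xi_y$ is nonnegative and subharmonic, so $\Xi_y\le Cr^2$ on $|\zeta|\le r/4$. The triangle inequality for $\sqrt Y$ gives $Y(z,z+\zeta)\le Cr^2$ for $|\zeta|\le4r_0:=r/8$. The singular values of $H(\zeta)=U(\zeta)-U(0)$ are the tangents of the principal angles. Hence $\|H\|_F\le1/2$ on this disc, and there
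$$
\Xi_z=\log\det(I+H^*H),\qquad Y(z,z+\cdot)=\Tr\big[H^*H(I+H^*H)^{-1}\big].
$$

The squared Frobenius norm of the last $\ell$ rows of $U(\zeta)$ is subharmonic and at most $3\sum_{i>n-\ell}P_{ii}(z+\zeta)$. By Lemma \ref{apriori}(iii), its supremum over $|\zeta|\le r_0$ has $L^p$ norm $O(\ell^2/n)$. Markov's inequality gives the claimed bound on these rows.

By Cauchy's estimates, $q(z+\zeta)=\partial\bar\partial\Xi_z(\zeta)$ has an absolute Lipschitz constant on $|\zeta|\le2r_0$. Given $\tau>0$, finitely many test functions in \eqref{Dmom} therefore give $|q-1|\le\tau$ on $|\zeta|\le r_0$. In particular $\|U'(0)\|_F^2=q(z)\in[1-\tau,1+\tau]$. Let $\phi$ be a fixed radial bump function supported in $|\zeta|\le r_0$. By \eqref{jensen} and \eqref{Ymom}, both $\int\phi\,\Xi_z$ and $\int\phi\,Y$ equal $\int\phi|\zeta|^2+O(\tau)$. Since $\log(1+x)-x/(1+x)\ge cx^2$ on $[0,1]$, we get $\int\phi\|H\|^4\lesssim\tau$. As $\int\phi\,\bar\zeta H=U'(0)\int\phi|\zeta|^2$, it follows that
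\begin{equation}\label{rank}
\|U'(0)\|\lesssim\tau^{1/4},\qquad1-\tau\le\|U'(0)\|_F^2\le1+\tau .
\end{equation}
If $\tau$ is small in terms of $d$, the $d-1$ largest squared singular values have sum at most $1/4$. So the $d$-th is at least $1/(4\ell)$.

(ii) Since $P$ increases with $\ell$, we may assume $\ell\ge n^\nu$ with $\nu$ arbitrarily small. Then (i) holds w.o.p. Let $U$ be the frame at $w$. Subharmonicity of $\|P(z)U(\zeta)\|_F^2$ gives
$$
\Tr P(z)P(w)\lesssim\int\phi(\zeta)\big(\ell-Y(z,w+\zeta)\big)\dd\zeta\prec\frac{\ell^2}{\rho^2}+\frac\ell\rho+\Big(\frac\ell\rho\Big)^{1/2}+n^{-1/13},
$$
by \eqref{Ymom} with $\rho=1+|z-w|\lesssim\sqrt n$. By Lemma \ref{apriori}(ii), the derivatives of $P$ in $z$ are polynomially bounded. So a net gives the simultaneous statement.

(iii) By a net, \eqref{rank} holds w.o.p.\ at all bulk points. Hence $\|P(z)-P(w)\|\lesssim\tau^{1/4}|z-w|$, and $\sqrt{Y(z,\cdot)}$ is $2$-Lipschitz. We claim that $Y(z,w)\ge|z-w|^2/4$. If $|z-w|$ is below a small absolute constant $r_1$, this follows from Taylor's formula for $H$. Otherwise it follows from the Lipschitz bound and the second part of \eqref{Ymom}, applied to a bump function of radius $r_1/100$. We conclude as after \eqref{rank}.
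\end{proof}

\subsection{The kernel at a fixed level}
Let $m$ be a large fixed integer, and write $V(\zeta)$ for the frame at $z$ at level $m$. Let $\mu(\zeta)$ be $-(z+\zeta)$ times the last $m$ rows of $V(\zeta)$. Define $\Gamma(z)$ as the least integer $1\le t<n$ such that the frame exists for $|\zeta|\le1/t$ and satisfies
$$
\sup_{|\zeta|\le1/t}\|V(\zeta)\|\le2,\qquad\sup_{|\zeta|\le1/t}\|\mu(\zeta)\|\le t,\qquad s_1(V'(0))\ge1/t .
$$
If there is no such $t$, put $\Gamma(z)=n$. This variable depends only on the first $n-m$ rows.

\begin{lem}\label{gamma}
At level $m$ the following hold for bulk points $z,w$.
\begin{enumerate}
\item[(i)] If $m\ge m_0(p)$, then $\E\Gamma(z)^p\lesssim1$.
\item[(ii)] $P_{bb}(z)\prec1/n$ and $\|P(z)P(w)\|\prec|z-w|^{-1/14}$, simultaneously for all $b,z,w$.
\item[(iii)] Let $0<\beta\le\nu_0/5$ and $n^{-\beta}\le|z-w|\le n^\beta$. Then w.o.p.\ $|(I-P(w))v|\ge n^{-22\beta}|v|$ for all $v\in\ker B(z)$.
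\end{enumerate}
\end{lem}
\begin{proof}
Part (ii) is contained in Lemmas \ref{apriori} and \ref{high}.

For (i), let $d=2m$ and $2d\le\ell\le n^{\nu_0}$. Condition on the first $n-\ell$ rows, and assume the conclusions of Lemma \ref{apriori}(i) and Lemma \ref{high}(i),(ii). Let $\Phi(\zeta)$ consist of the rows $n-\ell+1,\dots,n-m$ of $(X-z-\zeta)U(\zeta)$. It has size $(\ell-m)\times\ell$, and the kernel at level $m$ is $U(\zeta)\ker\Phi(\zeta)$. By Cauchy's formula and subgaussian tails, $\|\Phi(\zeta)\|\lesssim\ell^2$ on $|\zeta|\le r_0/2$ with probability $1-O(\ell^{-j})$, for every $j$.

Let $\Pi$ be the projection onto the top $d$ right singular vectors of $U'(0)$. We claim that
\begin{equation}\label{rect}
\P\big(s_1(\Phi(0))\le\ell^{-2}\big)\lesssim\ell^{-m},\qquad\P\big(s_1(\Phi(0)|_{\ker\Pi})\le\ell^{-2}\big)\lesssim\ell^{-(d-m)}.
\end{equation}
By Lemmas \ref{couple} and \ref{realcov}, up to an error $\ell^{-3}$ we may replace $\Phi(0)$ by the sum of a matrix of i.i.d.\ complex Gaussians of variance $1/2$ and an independent matrix. Suppose that a matrix with $e$ more columns than rows, and at most $\ell$ rows, has $s_1\le2\ell^{-2}$. Then some row is within $2\ell^{-3/2}$ of the span of the others. For our Gaussian matrices this has probability $O(\ell^{1-3(e+1)})$. Applying this to $\Phi(0)$ and to the transpose of its restriction proves \eqref{rect}.

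Assume that none of these exceptional events occurs. Let $Q(0)$ be an orthonormal basis of $\ker\Phi(0)$, and let $\Phi(0)^+$ be the pseudoinverse. For $|\zeta|\le c\ell^{-4}$ the matrix
$$
Q(\zeta)=\big[I+\Phi(0)^+(\Phi(\zeta)-\Phi(0))\big]^{-1}Q(0)
$$
is a basis of $\ker\Phi(\zeta)$ with $Q(0)^*Q(\zeta)=I$ and $\|Q(\zeta)\|\le4/3$. So $V=UQ$ is the frame at level $m$, with $\|V\|\le2$ and $\|\mu\|\lesssim\ell^2$. For a unit vector $x\in\ker\Phi(0)$ we have
$$
\ell^{-2}|(I-\Pi)x|\le|\Phi(0)(I-\Pi)x|=|\Phi(0)\Pi x|\lesssim\ell^2|\Pi x|,
$$
so $|\Pi x|\gtrsim\ell^{-4}$. The two terms of $V'(0)=U'(0)Q(0)+U(0)Q'(0)$ have orthogonal ranges. Hence $s_1(V'(0))\gtrsim\ell^{-5}$, and $\Gamma(z)\lesssim\ell^5$. We have shown that $\P(\Gamma(z)>t)\lesssim t^{-m/5}+n^{-\nu_0m}$. Since $\Gamma\le n$, this proves (i).

For (iii), take $\ell=\lceil n^{4\beta}\rceil$ and $d$ arbitrarily large. Define $\Pi$ using $(I-P(w))U(0)$ at level $\ell$ instead of $U'(0)$. By Lemma \ref{high}(iii) and the same argument, with probability $1-O(\ell^{-(d-m)})$ every unit vector of the level $m$ kernel at $z$ has distance at least $c|z-w|\ell^{-5}$ from the level $\ell$ kernel at $w$. The latter contains the level $m$ kernel at $w$.
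\end{proof}

\section{Main lemmas}\label{sec4}

Fix $A$, $O$ and $k_0$. We choose $m$ large, then $\beta>0$ small, and then $\varepsilon>0$ small. Exponents denoted by $C$ may depend on $m$ and $k_0$, but not on $\beta$ or $\varepsilon$. The exponent $C_*$ below is absolute, so by Lemma \ref{gamma}(i) we may assume that $\Gamma^{C_*}$ has bounded moments of order $4k_0$.

Let $\cF$ be generated by the first $n-m$ rows, and write $\P_\cF,\E_\cF$ for conditional probability and expectation. All counts are polynomially bounded. We may therefore work on the $\cF$-measurable event where Lemma \ref{gamma}(ii) holds, and where Lemma \ref{gamma}(iii) holds for all pairs of the grid defined below.

Let $W$ consist of the last $m$ rows of $X$. If $\Gamma=\Gamma(z)<n$, put
$$
F(\zeta)=WV(\zeta)+\mu(\zeta),\qquad f(\zeta)=\det F(\zeta),\qquad|\zeta|\le1/\Gamma.
$$
Completing $V(\zeta)$ to a basis makes $X-z-\zeta$ block triangular, with $F(\zeta)$ as one diagonal block and an invertible matrix as the other. So the zeros of $f$ are the eigenvalues of $X-z$ in this disc, with multiplicity. We denote Taylor coefficients at $0$ by $F_j,V_j,\mu_j,f_j$, and write $\mathbf F=(F_0,F_1,F_2)$. Note that $f_0,f_1,f_2$ are polynomials in $\mathbf F$. We have $V_0^*V_j=0$ for $j\ge1$, and Cauchy's estimates give
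\begin{equation}\label{jets}
\|V_j\|\le2\Gamma^j,\qquad\|\mu_j\|\le\Gamma^{j+1},\qquad\max_b|e_b^TV_j|\prec\Gamma^jn^{-1/2}.
\end{equation}
Let $L_*=\sup_{|\zeta|\le1/(2\Gamma)}\|F(\zeta)\|$. By Cauchy's formula and subgaussian tails,
\begin{equation}\label{Lstar}
\P_\cF(L_*>\Gamma x)\lesssim e^{-cx^2}.
\end{equation}

Let $\delta\ge n^{-1/4}$ be small, and put $\theta=\delta^\varepsilon$. Let $E_z$ be the event that some pair of eigenvalues of $X$ has distance in $\delta A$ and midpoint in the square $z+\delta[-\frac12,\frac12)^2$. Define
$$
\cK(\theta)=\big\{\mathbf F:\ \max_j\|F_j\|\le1/\theta,\ \ s_2(F_0)\ge\theta,\ \ |f_2|\ge\theta^m\big\},
$$
$$
\mathcal R_z=\big\{\Gamma(z)\le\theta^{-1/10},\ L_*\le\theta^{-1/5},\ \mathbf F\in\cK(\theta)\big\},\qquad\widetilde E_z=E_z\cap\mathcal R_z .
$$
Our grid is $\mathcal Z=n^{-1/4}\mathbb Z^2\cap\sqrt n\,O$, so that $\#\mathcal Z\sim|O|n^{3/2}$. The auxiliary count is
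$$
\widetilde N=\sum_{z\in\mathcal Z}\mathbf 1_{\widetilde E_z},\qquad\text{with }\delta=n^{-1/4}.
$$

To express $\widetilde E_z$ through $\mathbf F$, let $\cU$ be the set of $(-x-y,xy)\in\C^2$ with $|x-y|\in A$ and $(x+y)/2\in[-\frac12,\frac12)^2$. It is bounded and its boundary is a null set. Let $\cU^\tau$ be its $\tau$-neighborhood, and let $\cU_\tau$ be the set of points at distance more than $\tau$ from its complement. For a set $\mathcal V\subset\C^2$ put
$$
\cA(\mathcal V,\theta)=\Big\{\mathbf F\in\cK(\theta):\ \Big(\frac{f_1}{\delta f_2},\frac{f_0}{\delta^2f_2}\Big)\in\mathcal V\Big\}.
$$

\begin{lem}\label{rouche}
Fix $\tau>0$ and let $\delta$ be small. On $\mathcal R_z$,
$$
\mathbf F\in\cA(\cU_\tau,\theta)\ \Longrightarrow\ E_z\ \Longrightarrow\ \mathbf F\in\cA(\cU^\tau,\theta).
$$
On $\widetilde E_z$ there are exactly two eigenvalues within distance $\theta^{3m}$ of $z$.
\end{lem}
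\begin{proof}
On $\mathcal R_z$ we have $|f'''|\le\theta^{-m}$ for $|\zeta|\le\theta$. If $\mathbf F\in\cA(\cU_\tau,\theta)$, then Rouch\'e's theorem gives two zeros $\zeta_1,\zeta_2=O(\delta)$. On $E_z$ such zeros exist by definition. In both cases $f(\zeta)=(\zeta-\zeta_1)(\zeta-\zeta_2)g(\zeta)$, where $g$ is a second divided difference of $f$. Thus $|g(\zeta)-f_2|\lesssim\theta^{-m}(\delta+|\zeta|)$ and $|g'|\lesssim\theta^{-m}$. Since $|f_2|\ge\theta^m$, there is no other zero in $|\zeta|\le\theta^{3m}$. Moreover $f_1/f_2=-\zeta_1-\zeta_2+o(\delta)$ and $f_0/f_2=\zeta_1\zeta_2+o(\delta^2)$.
\end{proof}

Call a tuple of grid points \emph{separated} if their mutual distances exceed $n^\beta$. Let $S_k$ be the number of separated ordered $k$-tuples at all of whose points $\widetilde E_z$ occurs, with $\delta=n^{-1/4}$. The next two lemmas are proved in Sections \ref{sec5} and \ref{sec6}.

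\begin{lem}\label{leading}
For $k\le2k_0$, we have $\E S_k\to(\E\Upsilon(A\times O))^k$.
\end{lem}

\begin{lem}\label{errors}
For all small $\delta\ge n^{-1/4}$ and all bulk $z$,
\begin{equation}\label{err1}
\P(E_z)\lesssim\delta^6/\theta,\qquad\P(E_z\setminus\widetilde E_z)\lesssim\delta^6\theta^{1/20}.
\end{equation}
For $\delta=n^{-1/4}$,
\begin{equation}\label{err2}
\sum_{z,w\in\mathcal Z,\ 0<|z-w|\le n^\beta}\P(\widetilde E_z\cap\widetilde E_w)\lesssim n^{-1/8}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemmas \ref{equiv} and \ref{fact}]
Let $\delta=n^{-1/4}$. The grid has $O(\delta^{-6})$ points, and $O(\delta^{-3})$ grid squares meet the boundary of $\sqrt n\,O$. On $\widetilde E_z$ exactly one pair is assigned to the square at $z$. So \eqref{err1} proves Lemma \ref{equiv}.

By Lemma \ref{rouche}, the points counted by $\widetilde N$ are at least $n^{-\beta}$ apart. So at least $cn^{-4\beta}\widetilde N$ of them form a separated tuple, and $\widetilde N^{2k}\lesssim n^{8k\beta}(1+S_{2k})$. The falling factorial $\widetilde N(\widetilde N-1)\cdots(\widetilde N-k+1)$ equals $S_k$ unless one of the events in \eqref{err2} occurs. By the Cauchy--Schwarz inequality their expectations differ by $O(n^{4k\beta-1/16})=o(1)$. Lemma \ref{leading} now gives Lemma \ref{fact}.
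\end{proof}

\section{Estimates of the leading order term}\label{sec5}

\subsection{Close zeros of a determinant}
The first lemma is used both here and in Section \ref{sec6}. It matters that its exponents do not depend on $m$.

\begin{lem}\label{close}
Let $G_0=N_0+M_0$ and $G_1=N_1\Sigma+M_1$. Here $N_0,N_1$ are independent $m\times m$ matrices of i.i.d.\ complex Gaussians with variance in $[\frac12,2]$, and $M_0,M_1,\Sigma$ are deterministic with $s_1(\Sigma)\ge1/\Gamma$. For $L\ge1$ and a fixed $C_0\ge1$, let $\mathcal B$ be the event that there is a holomorphic matrix function $F$ on $|\zeta|\le C_0\delta$ such that $\det F$ has at least two zeros and
$$
\|F'\|,\|F''\|\le L,\qquad\|F(0)-G_0\|,\|F'(0)-G_1\|\le L\delta^2 .
$$
For $\delta^{1/3}\le\sigma\le1$, let $\mathcal D$ be the event that $s_2(G_0)\le2\sigma$ or $|\Tr(\adj(G_0)G_1)|\le C_0\delta\sigma^m$. Then
$$
\P(\mathcal B)\lesssim\Gamma^2L^{10}\delta^6,\qquad\P(\mathcal B\cap\mathcal D)\lesssim\Gamma^2L^{10}\delta^6\sigma^2 .
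$$
\end{lem}
\begin{proof}
Write $s_i=s_i(G_0)$ and $b=\min(s_2,1)$. Let $x,y$ be left and right unit singular vectors for $s_1$. We first show that on $\mathcal B$,
\begin{equation}\label{two}
s_1\lesssim L^2\delta^2/b,\qquad|x^*G_1y|\lesssim L^2\delta/b .
\end{equation}
If $b\le CL\delta$, this follows from $s_1\lesssim L\delta$ and $\|G_1\|\le2L$. Otherwise write $F$ in the singular bases of $G_0$. The block complementary to $x^*Fy$ has an inverse of norm $O(1/b)$ on the disc. Its scalar Schur complement $g$ satisfies
$$
|g''|\lesssim L^2/b,\qquad g(0)=s_1+O(L\delta^2),\qquad g'(0)=x^*G_1y+O(L\delta).
$$
Since $g$ has two zeros, $|g(0)|\lesssim\delta^2\sup|g''|$ and $|g'(0)|\lesssim\delta\sup|g''|$. This gives \eqref{two}.

Next, uniformly in $M_0$,
\begin{equation}\label{ball}
\P(s_1\le a)\lesssim a^2,\qquad\P(s_1\le a,\ s_2\le t)\lesssim a^2t^6.
\end{equation}
The first bound follows by considering distances between rows. For the second, let $S$ be the $2\times2$ Schur complement of the largest $(m-2)\times(m-2)$ minor of $G_0$. Then $|\det S|\lesssim s_1s_2$. Also $s_i(S)\ge s_i$, because $S^{-1}$ is a submatrix of $G_0^{-1}$. Hence $s_i(S)\lesssim s_i$ for $i=1,2$. For each fixed position of the minor, $S$ has a bounded density. The $2\times2$ matrices with $s_1\le a$ and $s_2\le t$ have volume $O(a^2t^6)$, which proves \eqref{ball}.

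Given $G_0$, the variable $x^*G_1y$ has density $O(\Gamma^2)$. So \eqref{two} and $t/2<b\le t$ hold together with probability $O(\Gamma^2L^8\delta^6t^2)$. Summing over dyadic $t$ bounds $\P(\mathcal B)$ and $\P(\mathcal B,\ s_2\le2\sigma)$. On the rest of $\mathcal B\cap\mathcal D$ we use
\begin{equation}\label{adj}
|\Tr(\adj(G_0)G_1)|=s_2\cdots s_m\,\big|x^*G_1y+O(s_1\|G_1\|/s_2)\big|.
\end{equation}
It gives $|x^*G_1y|\lesssim L^3\delta\sigma$. We repeat the dyadic sum with this in place of the second bound in \eqref{two}.
\end{proof}

\subsection{The Gaussian model}
Let $\mathbf G=(G_0,G_1,G_2)$, where $G_j=W^{\mathrm G}V_j+\mu_j$ and $W^{\mathrm G}$ is a standard \emph{complex} Gaussian $m\times n$ matrix independent of $\cF$. Then $G_0$ is independent of $(G_1,G_2)$, and $(G_0,G_1)$ is as in Lemma \ref{close}.

\begin{lem}\label{gauss}
There is an $\cF$-measurable variable $0\le\Lambda(z)\lesssim\Gamma(z)^{C_*}$ with the following property. Let $\mathcal V\subset\C^2$ be bounded with null boundary, let $c>0$, and suppose that $\Gamma(z)<n$. Then for small $\delta$,
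$$
\delta^{-6}\P_\cF\big(\mathbf G\in\cA(\mathcal V,c\theta)\big)\lesssim\Gamma(z)^{C_*}.
$$
As $\delta\to0$ the left side tends to $\operatorname{vol}(\mathcal V)\Lambda(z)$. For each $t$, the convergence is uniform in $n$, $z$ and the conditioning on $\{\Gamma(z)\le t\}$.
\end{lem}
\begin{proof}
In this proof $\delta>0$ is not tied to $n$, and the $f_j$ are evaluated at $\mathbf G$. On $\cA(\mathcal V,c\theta)$, Rouch\'e's theorem shows that $\det(G_0+\zeta G_1+\zeta^2G_2)$ has two zeros of size $O(\delta)$. Let $r$ be the Frobenius norm of $W^{\mathrm G}$ restricted to the span of the columns of $V_0,V_1,V_2$. On $\{j\le r<j+1\}$ we have $\|G_i\|\lesssim\Gamma^3(j+1)$. There the Gaussian density is at most $Ce^{-j^2/2}$ times the density with doubled variance. Apply Lemma \ref{close} with $L=C\Gamma^3(j+1)$ and sum over $j$. This gives the stated bound. For fixed $\sigma$ and small $\delta$ it also gives
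\begin{equation}\label{cut}
\P_\cF\big(\mathbf G\in\cA(\mathcal V,c\theta)\setminus\cK(\sigma)\big)\lesssim\Gamma^{C_*}\sigma\delta^6,
\end{equation}
because on this event either $L\ge1/\sigma$ or $\mathcal D$ occurs.

Let $0\le\psi\le1$ be a smooth function equal to $1$ on $\cK(\sigma)$ and supported in $\cK(\sigma/2)$. On its support some cofactor of $G_0$ is bounded below in terms of $\sigma$. By a partition of unity we may assume that it is the cofactor of a fixed entry. We use $(f_0,f_1)$ as coordinates in place of this entry of $G_0$ and the same entry of $G_1$. The change of variables is triangular, and its Jacobian is the fourth power of the modulus of the cofactor.

If $\Gamma\le t$, the density of $(G_0,G_1)$ is bounded and Lipschitz in terms of $t$. Moreover $G_2$ is the sum of an affine function of $G_1$, with coefficients bounded in terms of $t$, and an independent Gaussian matrix. Fix that matrix and the other coordinates. On $\cA(\mathcal V,c\theta)\cap\operatorname{supp}\psi$ we have $f_0,f_1=O(\delta)$, so $f_2$ and the weight differ by $O(\delta)$ from their values at $f_0=f_1=0$. The admissible $(f_0,f_1)$ therefore have volume $\delta^6(|f_2|^4\operatorname{vol}(\mathcal V)+o(1))$. Hence
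$$
\delta^{-6}\E_\cF\big[\psi(\mathbf G)\mathbf 1_{\cA(\mathcal V,c\theta)}(\mathbf G)\big]\to\operatorname{vol}(\mathcal V)\Lambda_\sigma
$$
uniformly on $\{\Gamma\le t\}$, where $\Lambda_\sigma$ depends on neither $\mathcal V$ nor $c$. By \eqref{cut}, $\Lambda_\sigma$ converges uniformly as $\sigma\to0$, and its limit $\Lambda$ has the required properties. We put $\Lambda=0$ if $\Gamma=n$.
\end{proof}

\subsection{Comparison with the Gaussian model}
Take a smooth probability density on triples of matrices that depends only on the three Frobenius norms and is supported where they are at most $1$. Rescale it by $\delta^2\theta^{3m}$ in the first two matrices and by $\theta^{3m}$ in the third. For fixed $\tau>0$, let $\Theta^+$ and $\Theta^-$ be its convolutions with the indicators of $\cA(\cU^{2\tau},\theta/2)$ and $\cA(\cU_{2\tau},2\theta)$.

On these sets, a perturbation of this size changes $f_1/(\delta f_2)$ and $f_0/(\delta^2f_2)$ by $o(1)$. So for small $\delta$,
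\begin{equation}\label{sand1}
\mathbf 1_{\cA(\cU_{3\tau},3\theta)}\le\Theta^-\le\mathbf 1_{\cA(\cU_\tau,\theta)},\qquad\mathbf 1_{\cA(\cU^\tau,\theta)}\le\Theta^+\le\mathbf 1_{\cA(\cU^{3\tau},\theta/3)}.
\end{equation}
By Lemma \ref{rouche}, whenever $\Gamma(z)\le\theta^{-1/10}$,
\begin{equation}\label{sand2}
\Theta^-(\mathbf F)\mathbf 1\{L_*\le\theta^{-1/5}\}\le\mathbf 1_{\widetilde E_z}\le\Theta^+(\mathbf F).
\end{equation}
By \eqref{Lstar}, the indicator on the left vanishes with conditional probability smaller than any power of $\delta$.

\begin{lem}\label{compare}
Let $\delta=n^{-1/4}$, $\Theta=\Theta^\pm$ and $k\le2k_0$. Let $(z_1,\dots,z_k)$ be separated, with $\Gamma(z_i)\le\theta^{-1/10}$. Write $\mathbf F^i,\mathbf G^i$ for the triples at $z_i$. Then
$$
\E_\cF\prod_{i=1}^k\Theta(\mathbf F^i)=\prod_{i=1}^k\E_\cF\Theta(\mathbf G^i)+O(\delta^{6k}n^{-\beta/30}).
$$
If instead $\delta$ is fixed and $k=1$, the two expectations differ by $o(1)$ as $n\to\infty$, uniformly.
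\end{lem}
\begin{proof}
\emph{Step 1: the Fourier transform of $\Theta$.} On the support of $\Theta$, some cofactor of $F_0$ has modulus at least $c\theta^{m-1}$, while $|f_0|\lesssim\delta^2\theta^{-m}$ and $|f_1|\lesssim\delta\theta^{-m}$. The coordinates used in Lemma \ref{gauss} give
\begin{equation}\label{L1}
|\widehat\Theta|\le\|\Theta\|_{L^1}\lesssim\theta^{-C}\delta^6 .
\end{equation}
Multiplying $F_0,F_1,F_2$ on the left by a common unitary matrix multiplies $f$ by a phase, and so preserves $\Theta$. Hence $\widehat\Theta$ is constant on the orbits of $U(m)$. Some column of a frequency $t$ has length at least $c|t|$, and it moves over a whole sphere in $\C^m$. So the orbit of $t$ contains at least $c|t|^{2m-1}$ points $t^{(j)}$ at mutual distance at least $1$. Since $0\le\Theta\le1$ is supported in a ball of radius $O(1/\theta)$, the Plancherel--P\'olya inequality gives $\sum_j|\widehat\Theta(t^{(j)})|^2\lesssim\theta^{-C}\|\Theta\|_{L^2}^2\lesssim\theta^{-C}$. Therefore
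\begin{equation}\label{decay}
|\widehat\Theta(t)|\lesssim\theta^{-C}|t|^{-m+1/2}.
\end{equation}

\emph{Step 2: the characteristic function.} Let $t_{ij}$ be the frequency dual to $F^i_j$, and write $t=(t',t'')$ with $t'=(t_{i0},t_{i1})_i$ and $t''=(t_{i2})_i$. By the smoothness of $\Theta$, in the Fourier inversion formula we may restrict to the box
$$
|t'|\le\sqrt n\,\theta^{-4m},\qquad|t''|\le\theta^{-4m},
$$
at the cost of an error smaller than any power of $n$. The means $\mu_j$ contribute the same phase in both models. The centered characteristic function of $(\mathbf F^i)_i$ is
$$
\varphi(t)=\prod_{a,b}\E e^{\mathrm i\Re(\xi x_{ba})},\qquad x=x(t)=\sum_{i,j}V^i_jt_{ij}^*\in\C^{n\times m}.
$$
Let $\varphi^{\mathrm G}$ be the corresponding function for independent $\mathbf G^1,\dots,\mathbf G^k$.

By \eqref{jets}, $|x_{ba}|\le\theta^{-1}n^{-1/2}|t|$. By Lemma \ref{gamma}(ii) and Cauchy's estimates, $\|(V^i_j)^*V^{i'}_{j'}\|\le n^{-\beta/20}$ for $i\ne i'$. In the real case the same bound holds for $(V^i_j)^TV^{i'}_{j'}$ and all $i,i'$, since $\overline{P(z)}=P(\bar z)$. Using \eqref{realvar} in the real case, we find in both cases that
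\begin{equation}\label{var}
v(t)^2:=\sum_{a,b}\E\big(\Re(\xi x_{ba})\big)^2=\frac12\sum_i\Big\|\sum_jV^i_jt_{ij}^*\Big\|_F^2+O(n^{-\beta/20}|t|^2).
\end{equation}
Since $v$ is a seminorm, $V_0^*V_1=0$ and $s_1(V_1)\ge1/\Gamma$, it follows that $v(t)\ge\theta|t'|-\theta^{-1}|t''|$.

Let $\xi'$ be an independent copy of $\xi$, and put
$$
\mathcal N(t)^2=\sum_{a,b}\E\operatorname{dist}\big(\Re((\xi-\xi')x_{ba}),2\pi\mathbb Z\big)^2 .
$$
Then $|\varphi|\le e^{-c\mathcal N^2}$, and $\mathcal N$ is even and subadditive. If $|t|\le2\sqrt n\,\theta^2$, all $x_{ba}$ are small, and so $\mathcal N(t)\gtrsim v(t)$.

Let $\mathcal P$ be the set of $t$ in the box with $\mathcal N(t)\le1/\theta$. Outside $\mathcal P$, $\varphi$ is smaller than any power of $n$. Two points of $\mathcal P$ with the same $t''$ and at distance at most $2\sqrt n\,\theta^2$ are in fact at distance $O(\theta^{-2})$, by subadditivity. The range of $t'$ is covered by $\theta^{-C}$ balls of radius $\sqrt n\,\theta^2$. Hence $\operatorname{vol}(\mathcal P)\lesssim\theta^{-C}$. Moreover every $t\in\mathcal P$ has $|t|\le\theta^{-5m}$ or $|t|\ge\sqrt n\,\theta^2$. In the box, $\varphi^{\mathrm G}$ is negligible outside $|t|\le\theta^{-5m}$.

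\emph{Step 3: inversion.} If $|t|\ge\sqrt n\,\theta^2$, then \eqref{decay} bounds one of the $k$ factors $\widehat\Theta$ by $\theta^{-C}\delta^{2m-1}$, and \eqref{L1} bounds the others. So this part of $\mathcal P$ contributes $O(\theta^{-C}\delta^{6k+1})$. If $|t|\le\theta^{-5m}$, then Taylor's formula and \eqref{var} give $|\varphi-\varphi^{\mathrm G}|\lesssim\theta^{-C}n^{-\beta/20}$. By \eqref{L1} this part contributes $O(\theta^{-C}n^{-\beta/20}\delta^{6k})$. The first assertion follows when $\varepsilon$ is small.

For fixed $\delta$, the function $\Theta$ is fixed, smooth and compactly supported, and $\varphi-\varphi^{\mathrm G}\to0$ locally uniformly by the same expansion. This gives the second assertion.
\end{proof}

\subsection{Proof of Lemma \ref{leading}}
Let $\overline\Lambda$ be the average of $\operatorname{vol}(\cU)\Lambda(z)$ over $z\in\mathcal Z$. By \eqref{sand1}, Lemma \ref{gauss} and the moment bound on $\Gamma$,
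\begin{equation}\label{Lk}
\delta^{-6}\mathbf 1\{\Gamma(z)\le\theta^{-1/10}\}\,\E_\cF\Theta^\pm(\mathbf G)-\operatorname{vol}(\cU)\Lambda(z)\longrightarrow0\quad\text{in }L^{2k_0}
\end{equation}
as $\delta\to0$ and then $\tau\to0$, uniformly in $n$ and $z$. We use this at two scales.

First take $\delta=n^{-1/4}$. The separated tuples form a fraction $1-o(1)$ of $\mathcal Z^k$, and $\delta^6\#\mathcal Z\to|O|$. So \eqref{sand2}, Lemma \ref{compare}, \eqref{Lk} and H\"older's inequality give
\begin{equation}\label{Sk}
\E S_k=\E\big(|O|\overline\Lambda\big)^k+o(1).
\end{equation}

Next keep the grid $\mathcal Z$, but fix $\delta$ while $n\to\infty$. By \eqref{sand2}, the second assertion of Lemma \ref{compare}, \eqref{Lk} and \eqref{err1},
$$
\lim_{\delta\to0}\limsup_{n\to\infty}\E\Big|\overline\Lambda-\delta^{-6}\,\E_\cF\frac1{\#\mathcal Z}\sum_{z\in\mathcal Z}\mathbf 1_{E_z}\Big|=0 .
$$
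The mesh of the grid tends to zero, and $E_0$ is a continuity set for $\mathrm{Gin}$. By Lemma \ref{lln}, the average of $\mathbf 1_{E_z}$ therefore tends to $\mathrm{Gin}(E_0)$ in $L^1$. The two-point function of $\mathrm{Gin}$ at distance $r$ is $\pi^{-2}(1-e^{-r^2})$, and the expected number of triples in a disc of radius $O(\delta)$ is $O(\delta^{12})$. Hence
$$
\lim_{\delta\to0}\delta^{-6}\,\mathrm{Gin}(E_0)=\frac12\int_A\frac{u^2}{\pi^2}\,2\pi u\dd u=\frac1\pi\int_Au^3\dd u .
$$
So $\overline\Lambda$ converges to this constant in $L^1$. It is bounded in $L^{4k_0}$, so it also converges in $L^{2k_0}$. With \eqref{Sk} this proves Lemma \ref{leading}.\qed

\section{Estimates of the error terms}\label{sec6}

We now prove Lemma \ref{errors}. From Section \ref{sec5} we use only Lemma \ref{close} and its proof.

\subsection{Proof of \eqref{err1}: degenerate gaps}
Let $\nu=\varepsilon/200$. By Lemma \ref{gamma}(i), it suffices to show that
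\begin{equation}\label{cond}
\P_\cF(E_z)\lesssim\Gamma^{C_*}\delta^{6-10\nu},\qquad\P_\cF(E_z\setminus\widetilde E_z)\lesssim\Gamma^{C_*}\delta^{6-10\nu}\theta^{1/10}.
\end{equation}
We take $C_*=400$. Then both bounds are trivial if $\Gamma>\delta^{-1/50}$, so assume $\Gamma\le\delta^{-1/50}\le n^{1/200}$.

Put $L=C\Gamma^3\delta^{-\nu}$. By \eqref{Lstar}, outside an event of probability $O(\delta^{10})$ we have $L_*\le\Gamma\delta^{-\nu}$, and so $\|F'\|,\|F''\|\le L$ for $|\zeta|\le1/(4\Gamma)$. Since $\delta^2\ge n^{-1/2}$, Lemma \ref{couple} and \eqref{jets} couple $(F_0,F_1)$ to a Gaussian pair $(G_0,G_1)$ within distance $L\delta^2$, outside an event of probability $O(\delta^{10})$.

In the complex case this pair is as in Lemma \ref{close}. In the real case, let $Q$ be an orthonormal basis of the span of the columns of $V_0$ and $V_1$. Then $\|Q^TQ\|\prec\Gamma^4n^{-1/28}$ by Lemma \ref{gamma}(ii), so Lemma \ref{realcov} applies. After conditioning on the independent summand given there, the pair is again as in Lemma \ref{close}.

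Outside the exceptional events $E_z$ implies $\mathcal B$, so $\P_\cF(E_z)\lesssim\Gamma^{32}\delta^{6-10\nu}$. This proves the first bound in \eqref{cond}. It also proves the second when $\Gamma>\theta^{-1/10}$.

Let $\Gamma\le\theta^{-1/10}$. Then $L_*\le\theta^{-1/5}$ and $\|F_j\|\le1/\theta$ for $j\le2$. So $\mathcal R_z$ can fail only if $s_2(F_0)<\theta$ or $|f_2|<\theta^m$. In the first case $s_2(G_0)\le2\theta$. In the second case the two zeros of $f$ force $|f_1|\lesssim\delta(|f_2|+\delta\theta^{-m})\lesssim\delta\theta^m$. Since $f_1=\Tr(\adj(F_0)F_1)$, the same bound holds for $\Tr(\adj(G_0)G_1)$. In both cases $\mathcal D$ occurs with $\sigma=\theta$, and Lemma \ref{close} gains a factor $\theta^2$. This proves \eqref{cond}.

\subsection{Proof of \eqref{err2}: nearby gaps}
Let $\delta=n^{-1/4}$. By Lemma \ref{rouche}, only pairs with $n^{-\beta}\le|z-w|\le n^\beta$ contribute. There are $O(n^{2\beta}\delta^{-8})$ such pairs, and $\delta^{5/8}=n^{-5/32}$. So it suffices to prove that
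\begin{equation}\label{pair}
\P_\cF(\widetilde E_z\cap\widetilde E_w)\lesssim n^{C\beta}\delta^{6+21/8}.
\end{equation}

Use Lemma \ref{couple} to replace $W$ by a Gaussian matrix, real in the real case. Let $G_0,G_1$ correspond to $F_0,F_1$ at $z$, and let $G'$ correspond to $F_0$ at $w$. The coupling error is at most $n^\beta\delta^2$. On $\widetilde E_z\cap\widetilde E_w$, Lemma \ref{rouche} and \eqref{adj} give
$$
s_1(G_0)\le n^{C\beta}\delta^2,\qquad|x^*G_1y|\le n^{C\beta}\delta,\qquad|\det G'|\le n^{C\beta}\delta^2,\qquad\|G'\|\le n^\beta,
$$
where $x,y$ are the singular vectors for $s_1(G_0)$. As in the proof of Lemma \ref{close}, the first two conditions have probability $O(n^{C\beta}\delta^6)$. It remains to bound the probability of the last two, given $G_0$ and $x^*G_1y$.

By Lemma \ref{gamma}(ii),(iii) and Lemma \ref{realcov}, each row of $(G_0,G')$ has covariance at least $n^{-C\beta}I$ as a real vector. So given $G_0$, the rows of $G'$ are independent and have covariance at least $n^{-C\beta}I$. Given $G_0$, the rows of $(G_1,G')$ are independent with a common covariance, and this is preserved under left multiplication by a real orthogonal matrix. Choose such a matrix that maps the real and imaginary parts of $x$ into the span of $e_1,e_2$. Then $x^*G_1y$ depends only on the first two rows. Conditioning on it leaves the other rows of $G'$ unchanged. The first two rows form a Gaussian vector in $\mathbb R^{4m}$, all but two of whose covariance eigenvalues are at least $n^{-C\beta}$.

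Put $s=\delta^{1/8}$. The $2\times m$ matrices of rank one have complex dimension $m+1$. So those with norm at most $n^\beta$ and smallest singular value at most $s$ are covered by $n^{C\beta}s^{-2(m+1)}$ balls of radius $2s$. The first two rows of $G'$ lie in this set with probability $O(n^{C\beta}s^{2m-4})=O(n^{C\beta}\delta^3)$.

Otherwise, let $d_i$ be the distance from the $i$-th row of $G'$ to the span of the preceding rows. The bound on $\det G'$ gives $d_3\cdots d_m\le n^{C\beta}\delta^{7/4}$. Given the preceding rows, $\E d_i^{-3/2}\lesssim n^{C\beta}$, because the span has complex codimension at least one. By Markov's inequality this case has probability $O(n^{C\beta}\delta^{21/8})$. This proves \eqref{pair}, and hence Lemma \ref{errors}.\qed

\section{The case of real entries}\label{sec7}

It remains to supply the two computations used for real $\xi$. The first relies only on \eqref{der} and \eqref{res}.

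\begin{lem}\label{transposed}
Let $\Psi=MP(w)J^T$, where $M=I$ or $M=I-P(z)$. The transposed terms contribute $O(\ell/|\bar w-w|+\ell/|\bar w-z|)$ to $\cL\Psi$. They contribute $O(\ell/|\bar w-y|)$ to $\nabla_\Psi u(y)$, and the same amount in trace norm to $\nabla_\Psi P(y)$.
\end{lem}
\begin{proof}
Since $X$ is real, $P(w)^T=P(\bar w)$. By \eqref{res}, the matrix $T(y)=R(y)JP(\bar w)$ has trace norm at most $\ell/|\bar w-y|$. By \eqref{der},
\begin{gather*}
\sum_{a,b}\partial_{ab}P(w)_{ba}=-\Tr T(w),\\
\sum_{a,b}\partial_{ab}(P(z)P(w))_{ba}=-\Tr\big(T(z)P(\bar z)\big)-\Tr\big(P(z)T(w)\big),\\
\sum_{a,b}\Psi_{ba}\partial_{ab}u(y)=\Tr\big(T(y)M^T\big),\qquad\sum_{a,b}\Psi_{ba}\partial_{ab}P(y)=-T(y)M^TP(y).
\end{gather*}
The bounds follow.
\end{proof}

\begin{lem}\label{realcov}
Let $Q$ have orthonormal columns and $\|Q^TQ\|\le1/2$, and let $g$ be a standard real Gaussian row. Then $gQ$ has the law of the sum of a row of i.i.d.\ complex Gaussians of variance $1/2$ and an independent Gaussian row.
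\end{lem}
\begin{proof}
For $x\in\C^n$,
\begin{equation}\label{realvar}
\E\big(\Re(gx)\big)^2=|\Re x|^2=\tfrac12|x|^2+\tfrac12\Re(x^Tx).
\end{equation}
For $x=Qt$ this is at least $|t|^2/4$, which is the corresponding variance for the complex Gaussian row. So the difference of the two covariance matrices is nonnegative.
\end{proof}

This completes the proof of Theorem \ref{main}.

\end{document}
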